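\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\allowdisplaybreaks

\def\cP{\mathcal{P}}
\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}
\def\e{\epsilon}
\def\E{\mathbf{E}}
\def\Wait{\textsc{Wait}}
\def\Spr{\textsc{Sprinkle}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Constructing spanning trees efficiently}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the controlled random graph process in which $K=K(n)$ random missing edges are offered at each round and at most one of them may be kept. We prove that any given $n$-vertex tree of bounded degree can be built w.h.p.\ within $(1+o(1))(1+(\log n)/2K)n$ rounds, while keeping only $(1+o(1))n$ edges. In particular, such a tree can be built on-line from the first $(1/2+o(1))n\log n$ edges of the random graph process, with only $o(n)$ of the selected edges left unused. Here the time and the number of edges are both asymptotically optimal.

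The theorem extends to all bounded degree graphs of girth $\omega(\log n)$ with at most one cycle in each component. It thus contains, up to the error terms, the results of Anastos on Hamilton cycles and perfect matchings. The condition on the girth is best possible.

The proof builds most of the graph greedily, corrects the defects by local surgery, and completes the embedding inside a random regular graph on the remaining vertices.
\end{abstract}

\section{Introduction}
In the random graph process the edges of $K_n$ arrive one at a time, in a uniformly random order. With high probability (w.h.p.), a Hamilton cycle appears after $(1/2+o(1))n\log n$ steps \cite{AKSz,Bol}. Only $n$ of these edges lie on the cycle. Frieze, Krivelevich and Michaeli \cite{FKM} asked how many edges have to be kept if each one must be kept or discarded on arrival, and showed that $O(n)$ suffice. Anastos \cite{Ana} proved that there is asymptotically no price for deciding on-line: a Hamilton cycle can be built within $(1/2+o(1))n\log n$ steps from $(1+o(1))n$ edges. He proved the corresponding statement for perfect matchings, and Lichev \cite{Lic} did so for $d$-connectivity.

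Which other spanning graphs can be built in this way? It was asked in \cite{FKM} whether every spanning graph of bounded degree can be built from $O(n)$ edges shortly after its threshold. Espuny D\'iaz, Garbe, Naia and Smith \cite{EGNS} showed that clique factors and powers of Hamilton cycles cannot. These graphs have many short cycles. The natural remaining case is that of spanning trees.

Spanning trees are difficult even if every edge may be kept. Alon, Krivelevich and Sudakov \cite{AKS} embedded almost spanning trees of bounded degree in $G(n,C/n)$. Montgomery \cite{Mon} proved Kahn's conjecture by showing that $G(n,C\log n/n)$ w.h.p.\ contains all spanning trees of maximum degree $\Delta$, where $C=C(\Delta)$, and suggested that $C=1+o(1)$ should suffice. Cohen Antonir, Lichev and Zhukovskii \cite{CLZ} recently made $C$ a large absolute constant. The value $1+o(1)$ was obtained for trees with linearly many leaves or a linearly long bare path by Hefetz, Krivelevich and Szab\'o \cite{HKS}, and for combs and related trees by Montgomery \cite{MonComb}. We show that any given tree of bounded degree can be built on-line at this time, with almost no waste.

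We work in the process of \cite{Ana}, which includes the Achlioptas process. It starts from the empty graph on $[n]$. At each round we are shown a uniformly random set of $K=K(n)$ edges missing from our graph, where $1\le K\le n$, and we irrevocably select at most one of them. For a sequence $H=H_n$ of $n$-vertex graphs, let $\cB_H$ be the set of pairs $(t,b)$ such that some algorithm w.h.p.\ builds a graph containing a copy of $H$ within $t$ rounds, selecting at most $b$ edges. Algorithms may be randomized, and their computation time is not restricted. A \emph{pseudoforest} is a graph with at most one cycle in each component. Forests have infinite girth.

\begin{theorem}\label{thm:main}
Fix $\Delta$. Let $H$ be an $n$-vertex pseudoforest with maximum degree at most $\Delta$ and girth $\omega(\log n)$. Then
$$\bigg(e(H)+o(n)+(1+o(1))\frac{n\log n}{2K},\ \ e(H)+o(n)\bigg)\in\cB_H.$$
\end{theorem}

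Suppose that $H$ has no isolated vertices. The number of edges in Theorem \ref{thm:main} is then asymptotically optimal. As for the time, Krivelevich, Lubetzky and Sudakov \cite{KLS} showed that for $K=O(\log n)$, after $(1-\e)(j/2+(\log n)/2K)n$ rounds of any algorithm, w.h.p.\ $n^{\Omega(1)}$ vertices have degree less than $j$. Together with $t\ge e(H)$, this shows that the time is asymptotically optimal when $K=o(\log n)$ and when $K=\omega(\log n)$. It is also optimal for $K=\Theta(\log n)$ if $H$ has $n^{o(1)}$ leaves or is a perfect matching. We do not claim optimality of the time in the remaining cases.

Our second theorem shows that the scale $\log n$ in the girth condition is the right one.

\begin{theorem}\label{thm:lower}
For every $A>0$ there is $c>0$ with the following property. Let $H$ be an $n$-vertex pseudoforest with at least $n/(A\log n)$ cycles. If $tK\le n^{3/2}$ and $b\le e(H)+cn$, then $(t,b)\notin\cB_H$.
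\end{theorem}

Thus, for $K=O(\log n)$, a factor of cycles of length $\ell$ can be built from $(1+o(1))n$ edges within $O(n\log n)$ rounds if and only if $\ell/\log n\to\infty$.

\begin{remark}\label{rem:var}
For $K=1$, both theorems also hold in the original process of \cite{FKM}, where each edge is drawn from those that have not been shown before. Our proofs cover this variation.
\end{remark}

\begin{corollary}
Let $T$ be an $n$-vertex tree of bounded degree. W.h.p.\ one can build a copy of $T$ by selecting, on-line, $(1+o(1))n$ of the first $(1/2+o(1))n\log n$ edges of the random graph process. In particular, $\log n/n$ is a sharp threshold for $G(n,p)$ to contain $T$.
\end{corollary}

The outline of our algorithm comes from \cite{Ana}: build most of the graph greedily, spend one long phase on the few vertices that are left behind, and finish in a small random graph where edges may be wasted. Two features of Hamilton cycles are used there that trees do not share. Paths can be joined in any order, and they can be rerouted regardless of their lengths. We replace the first by a second moment argument, and the second by a surgery that preserves the isomorphism type.

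Section \ref{sec:conf} contains the second moment argument, and Section \ref{sec:tools} collects the other tools. We prove Theorem \ref{thm:main} in Section \ref{sec:alg} and Theorem \ref{thm:lower} in Section \ref{sec:lower}. Throughout, $\Delta\ge3$ and $n$ is large. We write $N(X)$ for the external neighborhood of $X$, $N[X]=X\cup N(X)$, and $(d)_j=d(d-1)\cdots(d-j+1)$.

\section{Spanning subgraphs of the configuration model}\label{sec:conf}
Let $d$ be even and $N=dn$. A uniformly random perfect matching of the set of \emph{slots} $[n]\times[d]$ projects to a $d$-regular multigraph $G^*(n,d)$ on $[n]$. Only the following statement is used outside this section.

\begin{proposition}\label{prop:conf}
For every $\Delta$ there are an even $d$ and $c_0>0$ such that the following holds for large $n$. Let $J$ be a pseudoforest on $[n]$ with maximum degree at most $\Delta$ and girth at least $\log n$. Let $Q\subseteq[n]$ consist of at most one vertex, or of two vertices at distance at least $\log n$. With probability at least $c_0$ there is an embedding of $J$ into $G^*(n,d)$ that fixes every vertex of $Q$.
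\end{proposition}

Second moment arguments of this kind were carried out for Hamilton cycles in \cite{RW} and for cycle factors in \cite{KLW}; see \cite{DHZ} for factors of a fixed tree. For a general $J$ there is no usable formula for the second moment. We instead expand it around an explicit stationary point, in the spirit of the loop series of Chertkov and Chernyak \cite{CC}.

In this section $C$ denotes constants that depend only on $\Delta$, and never on $d$. We take $d$ large in terms of these. Put
$$h=e(J)\le n,\qquad \rho=2h/N\le 2/d,\qquad q=1-\rho.$$
We identify an edge set with the graph it spans. Each vertex lies in at most $C^v$ connected subgraphs of $J$ with $v$ vertices. A connected subgraph is \emph{special} if it contains a cycle or a vertex of $Q$. By the girth assumption, at most $C^v$ special subgraphs have $v$ vertices.

For $0\le c\le a,b\le\Delta$ let
$$u(a,b,c)=\frac{(d-a)_{b-c}}{(d)_b}=\frac{(d)_{a+b-c}}{(d)_a(d)_b}.$$
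This is the probability that independent random injections of an $a$-set and a $b$-set into $[d]$ agree on $c$ prescribed disjoint pairs and have no other value in common. We have $u(a,b,c)\le(2/d)^c$ and $|u(a,b,0)-1|\le\Delta^2/d$. For $a>c$,
\begin{equation}\label{eq:pascal}
(b-c)\,u(a,b,c+1)+u(a,b,c)=u(a-1,b,c),
\end{equation}
where the first term is absent if $b=c$.

A \emph{type} is an isomorphism class of trees on at most $n$ vertices, in which each vertex $w$ has an integer label $a_w$ with $\max\{1,\deg w\}\le a_w\le\Delta$. At most $C^v$ types have $v$ vertices. For types $\tau,\sigma$ with labels $a,b$ respectively, let
$$M(\tau,\sigma)=d^{e(\tau)}\sum_{\psi}\prod_{w\in V(\tau)}u(a_w,b_{\psi(w)},\deg_\tau w)\ -\ \mathbf 1_{v(\tau)=v(\sigma)=1},$$
where $\psi$ runs over the isomorphisms of the underlying unlabelled trees. The matrix $M$ is symmetric, and $|M(\tau,\sigma)|\le(C/\sqrt d)^{v(\tau)}$.

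Let $A\subseteq E(J)$. A \emph{piece} of $A$ is a subtree of $A$, possibly a single vertex, labelled by the degrees in $A$. Let $n_\tau(A)$ be the number of pieces of type $\tau$. A \emph{packing} $\Gamma$ is a set of vertex-disjoint pieces, and $e(\Gamma)$ is their total number of edges. For a complex vector $x$ indexed by the types, $x^\Gamma$ denotes the product of the entries that correspond to the pieces in $\Gamma$. Define
$$z_A(\alpha,x)=\sum_{\Gamma}(q\alpha)^{e(\Gamma)-|A|}x^\Gamma .$$
This is multiplicative over the components of $A$. Let $z_A^W$ be the same sum restricted to packings that avoid a vertex set $W$, and put $Z_W=z^W_{E(J)}$.

For a function $f$ of edge sets, let $\widehat f(A)=\sum_{B\subseteq A}(-1)^{|A\setminus B|}f(B)$. Let $\cL f$ be the sum of $\widehat f(A)$ over the subtrees $A$ of $J$ with at least one edge. Then $\cL$ is linear, it depends only on the values of $f$ on forests, and it maps $A\mapsto|A|$ to $h$. Set
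$$g_\tau=\cL n_\tau,\qquad x^*=Mg/n .$$
Whether a given subtree with $v$ vertices is a piece of type $\tau$ depends only on the at most $\Delta v$ edges that meet it. The transform of this indicator vanishes on every set containing another edge. Hence
\begin{equation}\label{eq:gx}
|g_\tau|\le C^{v(\tau)}n,\qquad |x^*_\tau|\le(C/\sqrt d)^{v(\tau)}.
\end{equation}

\begin{lemma}\label{lem:ident}
For every forest $A\subseteq E(J)$, at the point $(1,x^*)$ we have
$$z_A=1,\qquad \partial z_A/\partial x_\tau=n_\tau(A),\qquad \partial z_A/\partial\alpha=-q|A|.$$
Moreover,
\begin{equation}\label{eq:sums}
\sum_\tau v(\tau)g_\tau x^*_\tau=0,\qquad\sum_\tau e(\tau)g_\tau x^*_\tau=\rho h,\qquad \sum_\tau g_\tau x^*_\tau=-\rho h.
\end{equation}
\end{lemma}
\begin{proof}
Put $p_\tau=x^*_\tau+\mathbf 1_{v(\tau)=1}$, and put $p=1$ for a single vertex with label $0$. Since $u(1,b,0)-1=-b/d$, a single vertex with label $1$ has $p=1-2h/dn=q$.

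Suppose that $a_w>\deg_\tau w$. Form $\tau^+$ by attaching a leaf with label $1$ to $w$, and form $\tau^-$ by decreasing $a_w$ by one. We claim that
\begin{equation}\label{eq:rec}
p_{\tau^+}+p_\tau=p_{\tau^-}.
\end{equation}
For a forest $B$, the quantity $\sum_\sigma M(\tau,\sigma)n_\sigma(B)$ is a sum over the embeddings of $\tau$ into $B$. If an embedding sends $w$ to a vertex of degree $b$, then it has exactly $b-\deg_\tau w$ extensions to $\tau^+$. The new leaf contributes $d\cdot u(1,b',1)=1$. So \eqref{eq:pascal} shows that these quantities satisfy \eqref{eq:rec}; the corrections for single vertices are the same on both sides. Applying $\cL/n$ proves the claim.

For a labelled tree $T$ let
$$y(T)=\sum_{F\subseteq E(T)}q^{|F|-e(T)}\prod_P p_P,$$
where $P$ runs over all the components of $(V(T),F)$. Suppose that $T$ has a leaf with label $1$, adjacent to $w$. By \eqref{eq:rec}, deleting this leaf and decreasing $a_w$ by one does not change $y(T)$. Repeating this, we get $y(T)=1$ if all the labels equal the degrees. We get $y(T)=q$ if one label exceeds the degree by one and the others equal the degrees.

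Summing over which isolated vertices of $F$ are pieces shows that $z_A(1,x^*)$ is the product of $y$ over the components of $A$. So it equals $1$. Now fix a piece $P$, consider the terms in which $P$ is a component of $F$, and omit the factor $p_P$. Each edge leaving $P$ contributes $q^{-1}$ and the subtree behind it contributes $q$. These terms therefore sum to $1$, which gives the derivative in $x_\tau$. Similarly, the terms in which a fixed edge is not in $F$ sum to $q^{-1}q^2=q$, which gives the derivative in $\alpha$.

We have shown that the terms in which $P$ is a component sum to $p_P$, and that those in which a fixed edge is in $F$ sum to $\rho$. Counting vertices and edges gives $\sum_Pv(P)p_P=v(A)$ and $\sum_Pe(P)p_P=\rho|A|$. That is, $\sum_\tau v(\tau)n_\tau(A)x^*_\tau=0$ and $\sum_\tau e(\tau)n_\tau(A)x_\tau^*=\rho|A|$. Apply $\cL$ and use $v(\tau)-e(\tau)=1$ to obtain \eqref{eq:sums}.
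\end{proof}

\begin{lemma}\label{lem:quad}
There is $D=D(\Delta)\ge100$ such that the following holds for large $d$, with $\|x\|=\max_\tau D^{v(\tau)}|x_\tau|$. For all $W\subseteq[n]$, all complex $x$ and all real $\alpha$ with $|\alpha-1|\le1/D$,
$$|Z_W(\alpha,x)|\le C^{|W|+1}\exp\Big(\operatorname{Re}\,g\cdot(x-x^*)-qh(\alpha-1)+Cn\big(\|x-x^*\|^2+(\alpha-1)^2\big)\Big).$$
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the complex polydisc given by $|\alpha-1|\le1/D$ and $\|x-x^*\|\le1$. For large $d$ we have $\|x^*\|\le1$, and $|(q\alpha)^{-1}-1|\le2/D$ on $\mathcal D$. By M\"obius inversion and multiplicativity, $Z_W$ is the sum of $\prod_A\widehat z^{\,W}_A$ over all families of vertex-disjoint connected nonempty edge sets $A$.

Let $A$ be connected with $j$ edges. Group the terms of $\widehat z^{\,W}_A$ by the vertex set $S$ of the packing. An edge that misses $S$ can be summed out, and gives the factor $(q\alpha)^{-1}-1$. At most $\Delta|S|$ edges meet $S$. Each of them has three states (absent, in the packing, or present but not in the packing), with weights of modulus at most $2$. Also $|x^\Gamma|\le(2/D)^{|S|}$. So on $\mathcal D$,
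$$|\widehat z^{\,W}_A|\le2^{j+1}6^j(2/D)^{j/\Delta}\le\eta^j,$$
where $\eta$ can be made arbitrarily small by the choice of $D$.

For $U\subseteq[n]$ let $Y(U)$ be the sum of $\prod_A\widehat z_A$ over those families that consist of subtrees of $J[U]$. For $w\in U$,
$$Y(U)=Y(U\setminus\{w\})+\sum_{A\ni w}\widehat z_A\,Y(U\setminus V(A)).$$
Induction on $|U|$, as in Dobrushin \cite{Dob}, shows that on $\mathcal D$ we have $Y(U)\ne0$ and
$$|Y(U)/Y(U\setminus\{w\})-1|\le\sum_{j\ge1}(2C\eta)^j\le1/2.$$
Write $Y=Y([n])$. Separating the sets $A$ that meet $W$ or contain a cycle, and taking the product below over these sets, we get
$$|Z_W|\le2^{|W|}|Y|\prod_A\big(1+2^{v(A)}\eta^{|A|}\big)\le C^{|W|+1}|Y|.$$

The sum of the principal logarithms of $n$ successive ratios is an analytic branch of $\log Y$ on $\mathcal D$, of modulus at most $n$. By Lemma \ref{lem:ident}, $\widehat z_A(1,x^*)=0$ for every nonempty tree $A$. So $\log Y$ vanishes at the center of $\mathcal D$, and its differential there is $\sum_A\mathrm d\widehat z_A=g\cdot \mathrm dx-qh\,\mathrm d\alpha$. Apply the Schwarz lemma on complex lines through the center. It shows that $\log Y$ differs from its linear part by at most $2n\max\{D|\alpha-1|,\|x-x^*\|\}^2$. This proves the lemma when $\|x-x^*\|\le1$.

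If $\|x-x^*\|>1$, use the trivial bound $|Z_W|\le C^n(1+\|x\|)^n$. For large $D$, \eqref{eq:gx} gives $|g\cdot(x-x^*)|\le n\|x-x^*\|$, so the quadratic term absorbs everything.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}]
A \emph{placement} consists of a permutation $\phi$ of $[n]$ that fixes $Q$ pointwise and, for each vertex $w$, an injection of the edges at $w$ into the slots of $\phi(w)$. It determines $h$ disjoint pairs of slots. It is \emph{present} if they all belong to the random matching. Let $X$ be $(Nq)^h$ times the proportion of placements that are present. By Stirling's formula,
$$(\E X)^2=\bigg(\frac{(Nq)^h}{(N-1)(N-3)\cdots(N-2h+1)}\bigg)^2\sim q^Ne^{2h}\ge e^{-4n/d}.$$
Since $\Pr(X>0)\ge(\E X)^2/\E X^2$, it suffices to prove that $\E X^2\le Cq^Ne^{2h}$.

\emph{An integral formula.} Let $\xi$ be a $\chi^2$ variable with $N+1$ degrees of freedom, and let $\zeta$ be an independent Gamma variable of shape $n+1$ and scale $1$. Then $\E\xi^{-j}$ is the probability that $j$ given disjoint pairs are in the matching, and $\E\zeta^{-k}=1/(n)_k$ for $k\le n$. Two placements can both be present only if every slot used by both lies in a pair used by both. Let $\pi$ be their relative permutation and $F$ the set of edges giving the common pairs. Then
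$$\E X^2=\frac1{(n-|Q|)!}\,\E\bigg[\Big(\frac{Nq}\xi\Big)^{2h}\sum_{\pi}\sum_{F}\xi^{|F|}\prod_{w}u\big(\deg_Jw,\deg_J\pi(w),\deg_Fw\big)\bigg],$$
where $\pi$ fixes $Q$ pointwise and $F,\pi(F)\subseteq E(J)$.

For each $w\notin Q$ that is isolated in $F$, write $u=1+(u-1)$ and expand. Call $w$ \emph{free} if the term $1$ is chosen. Apart from the free vertices, the components of $([n],F)$ are special subgraphs and pieces, and $\pi$ matches them with their images. If they cover $k$ vertices, then $\pi$ has $(n-k)!$ extensions to the free vertices, and
$$(n-k)!/(n-|Q|)!=(n)_{|Q|}\,\E\zeta^{-k}.$$
Put $\alpha=\xi/(Nq^2)$ and $\beta=\zeta/n$. Replacing the overall factor $(n)_{|Q|}$ by $n^{|Q|}$, we obtain $\E X^2\le\E\,\Xi(\alpha,\beta)$, where
$$\Xi(\alpha,\beta)=(q\alpha)^{-2h}\sum\prod_{(P,P')}(q\alpha)^{2e(P)}\Psi(P,P').$$
The sum is over two vertex-disjoint families of special subgraphs and pieces, in each of which the special subgraphs cover $Q$, and over the bijections between them that match pieces with pieces. For pieces of types $\tau,\sigma$ the weight is
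$$\Psi(\tau,\sigma)=\alpha^{-e(\tau)}\beta^{-v(\tau)}M(\tau,\sigma)/n.$$
For special subgraphs with $v$ vertices and $j\ge v-1$ edges it is
\begin{equation}\label{eq:special}
\Psi(P,P')=\alpha^{-j}\beta^{-v}\,n^{j-v+|Q\cap V(P)|}\,d^j\sum_\psi\prod_wu\ \le\ \alpha^{-j}\beta^{-v}C^vd^{-j},
\end{equation}
where $\psi$ runs over the isomorphisms that fix the vertices of $Q$. For the inequality, note that the exponent of $n$ is at most $2$, and that it is positive only if $v\ge\log n$.

\emph{The tails.} Write $\Xi=\sum_{k\le n}\Xi_k(\alpha)\beta^{-k}$. At $\alpha=\beta=1$, the sum of $6^{v(P)}|\Psi(P,P')|$ over all pairs is at most $Cn/\sqrt d+C$. Hence
$$\sum_k6^k|\Xi_k(\alpha)|\le \max\{1,\alpha^{-2n}\}\,e^{Cn/\sqrt d}.$$
We have $\E\beta^{-k}\le e^k$ and $\E\alpha^{-4n}\le16^n$. For large $d$ we also have $\Pr(|\alpha-1|>1/D)\le e^{-10n}$. By Cauchy--Schwarz, the event $|\alpha-1|>1/D$ contributes at most $e^{-n}$ to $\E|\Xi|$. Next,
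$$\E\big[\beta^{-k};\ \beta\notin[\tfrac12,2]\big]\le\E\big[\beta^{-k}e^{n(1/2-\beta)}\big]+\E e^{n(\beta-2)/2}\le3e^{-n/6}6^k.$$
So the event that $|\alpha-1|\le1/D$ and $\beta\notin[\frac12,2]$ contributes at most $e^{-n/10}$. Both contributions are negligible.

\emph{The main region.} Fix $\alpha,\beta$ with $|\alpha-1|\le1/D$ and $\beta\in[\frac12,2]$, and regard $\Psi$ as a symmetric matrix indexed by the types. Define a bilinear form on polynomials in $x$ through the generating function $\langle e^{a\cdot x},e^{b\cdot x}\rangle=e^{a\cdot\Psi b}$. On two monomials, it is the sum of $\prod\Psi$ over the bijections between their factors. Fix the matched special subgraphs, and let $W,W'$ be the vertex sets they cover. The rest of the sum defining $\Xi$ is then $\langle Z_W,Z_{W'}\rangle$.

Let $\omega_\tau$ be independent standard complex Gaussians, and put
$$y_\tau=\frac{d^{-v(\tau)/4}\omega_\tau}{\sqrt n},\qquad y'_\sigma=\sqrt n\sum_\tau\Psi(\tau,\sigma)\,d^{v(\tau)/4}\,\overline{\omega_\tau}.$$
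Then $\E e^{a\cdot y+b\cdot y'}=e^{a\cdot\Psi b}$. Consequently
\begin{equation}\label{eq:shift}
\langle f,f'\rangle=e^{-g\cdot\Psi g}\ \E\big[f(\Psi g+y)\,f'(\Psi g+y')\,e^{-g\cdot y-g\cdot y'}\big].
\end{equation}
Indeed, this is immediate for exponentials, and it follows for polynomials by differentiation.

Both $\sqrt n\|y\|$ and $\sqrt n\|y'\|$ are at most $\sum_\tau(Cd^{-1/4})^{v(\tau)}|\omega_\tau|$. The coefficients sum to at most $Cd^{-1/4}$, so Jensen's inequality gives $\E\exp(Cn\|y\|^2+Cn\|y'\|^2)\le2$. Also $(\Psi g)_\tau=\alpha^{-e(\tau)}\beta^{-v(\tau)}x^*_\tau$. Writing $r^2=(\alpha-1)^2+(\beta-1)^2$, we get from \eqref{eq:gx}, \eqref{eq:sums} and Taylor's formula that
$$\|\Psi g-x^*\|^2\le Cr^2/d,\qquad g\cdot\Psi g\le-\rho h-\rho h(\alpha-1)+Cnr^2/\sqrt d.$$
Apply Lemma \ref{lem:quad} to both factors in \eqref{eq:shift}. The terms linear in $y$ and $y'$ cancel. Apart from the quadratic terms, the exponent that remains is $g\cdot\Psi g-2g\cdot x^*-2qh(\alpha-1)$. By \eqref{eq:special}, the sum over the special subgraphs, with the extra weight $C^{|W|+|W'|}$, is at most $\exp(\sum_{v\ge1}C^vd^{1-v})\le C$. Since $\rho h+2qh=N(1-q^2)/2=2h-\rho h$, we conclude that
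$$|\Xi|\le C\exp\Big(\rho h-\tfrac N2(1-q^2)(\alpha-1)+Cn(\alpha-1)^2+Cn(\beta-1)^2/\sqrt d\Big).$$
In this region, Stirling's formula bounds the density of $\beta$ by $\sqrt n\,e^{-n(\beta-1)^2/4}$. It bounds the density of $\alpha$ by
$$C\sqrt N(q^2\alpha)^{N/2}e^{N(1-q^2\alpha)/2}\le C\sqrt N\,q^N\exp\Big(2h-\rho h+\tfrac N2(1-q^2)(\alpha-1)-\tfrac N8(\alpha-1)^2\Big).$$
For large $d$, the product of the three bounds is at most
$$Cq^Ne^{2h}\sqrt{Nn}\,\exp\big(-N(\alpha-1)^2/16-n(\beta-1)^2/8\big).$$
Its integral is at most $Cq^Ne^{2h}$, as required.
\end{proof}

\section{Sprinkling, expansion and patches}\label{sec:tools}

\subsection{Two operations}
An \emph{arc} is an ordered pair $(v,w)\in[n]^2$, with \emph{head} $w$. We may \emph{acquire} an arc if it is a loop or if the edge $vw$ has been selected. The algorithm accesses the process through two operations. Each has a \emph{cost}, which bounds the number of edges it selects. Its number of rounds is at most its cost plus its number of \emph{idle} rounds. We count idle rounds only among the first $n\log^2n$ rounds, since a longer run has failed in any case.

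\begin{lemma}\label{lem:ops}
The following operations are available, conditionally on the outcomes of all the earlier ones.
\begin{itemize}
\item $\Wait(\cP)$, for a set $\cP$ of at least $n^{3/2}$ edges, selects one edge of $\cP$. It has cost $1$, and the expected number of idle rounds is at most $n^2/(K|\cP|)$.
\item $\Spr(\cP,\lambda)$, for a set $\cP$ of arcs and $\lambda\le\log n$, acquires each arc of $\cP$ an independent $Po(\lambda/n)$ number of times. Its expected cost is $\lambda|\cP|/n$. The number of idle rounds is dominated by $Po((1+o(1))\lambda n/K)$.
\end{itemize}
Up to an event of probability $o(1)$, the same holds in the variation of Remark \ref{rem:var}.
\end{lemma}
\begin{proof}
We use the inequality $1/(1-(1-p)^K)\le1+1/(Kp)$. For $\Wait$, select the first edge of $\cP$ that is shown. At least half of $\cP$ is still available, so the inequality applies with $p=|\cP|/n^2$.

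For $\Spr$, first turn each round into $K$ independent uniform arcs. Draw uniform arcs one at a time. Keep a drawn arc if it is a loop, or if its edge has already been selected or used in this round. Otherwise replace it by a random unused edge of the current offer, randomly oriented. In each round acquire the first arc that lies in $\cP$, and call the round idle if there is none. With $p=|\cP|/n^2$, run a Poisson number of rounds with mean $\lambda np/(1-(1-p)^K)$. The claims follow by Poisson splitting.

In the variation we may simulate independent exponential clocks of rate $1$, each edge being shown when its clock rings. We give up at time $\log^3n/n$, which w.h.p.\ comes after round $n\log^2n$. At each moment we \emph{watch} a set of edges. We select every edge that rings while it is watched, and our decisions ignore all other rings. Given these observations, the clocks of the unselected edges are independent, each conditioned not to have rung while it was watched. $\Wait$ works as before.

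For $\Spr$ use a time window of length $(1+1/\log n)2\lambda/n$. An unselected edge rings in it with conditional probability at least $2\lambda/n$. If $j$ orientations of the edge lie in $\cP$, watch it for the part of the window that makes this probability exactly $1-e^{-j\lambda/n}$. If it rings, sample the multiplicities of its orientations conditioned on a positive sum. For loops and for edges selected earlier, sample the multiplicities directly. The number of rounds in the window is dominated by $Po((1+o(1))\lambda n)$.
\end{proof}

\subsection{Embedding with room to spare}
A graph is \emph{$\mu$-joined} if it has an edge between any two disjoint sets of $\mu$ vertices. By the union bound,
\begin{equation}\label{eq:joined}
\Pr\big(G(m,p)\text{ is not $\mu$-joined}\big)\le4^me^{-p\mu^2}.
\end{equation}
We use the extendability method of Glebov, Johannsen and Krivelevich, which builds on \cite{FP,Hax}, in the form given in Section 3.1 of \cite{Mon}. Let $d\ge3$. A subgraph $S\subseteq G$ is \emph{$(d,\mu)$-extendable} if it has maximum degree at most $d$ and every set $X$ with $0<|X|\le2\mu$ satisfies
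$$\Big|\bigcup_{x\in X}N_G(x)\setminus V(S)\Big|\ge(d-1)|X|-\sum_{x\in X\cap V(S)}(\deg_Sx-1).$$
Put $\ell(d,\mu)=2\lceil\log(2\mu)/\log(d-1)\rceil+1$. Suppose that $G$ is $\mu$-joined and that $S$ is $(d,\mu)$-extendable with maximum degree at most $d/2$. Suppose also that $v(S)+\ell\le v(G)-10d\mu$ for some $\ell\ge1$. It is shown in \cite{Mon} that each of the following can then be done so that $S$ stays extendable:
\begin{itemize}
\item attach a new leaf to any given vertex of $S$;
\item if $\ell\ge\ell(d,\mu)$, join any two given vertices of $S$ by a path of length $\ell$ whose internal vertices are new.
\end{itemize}

\begin{lemma}\label{lem:embed}
Let $d\ge2\Delta+4$, and let $G$ be a $\mu$-joined graph on $m\ge20d\mu$ vertices. There is a set $V^\circ$ of at least $m-\mu$ vertices such that the following holds for every graph $J$ with maximum degree at most $\Delta$ and at most $m-12d\mu$ vertices.

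(a) If $J$ is a pseudoforest of girth greater than $\ell(d,\mu)$, then $G$ contains $J$.

(b) Let $J$ be a tree with one marked vertex, or with two marked vertices at distance at least $\ell(d,\mu)$. Then $J$ embeds in $G$ with the marked vertices sent to any prescribed distinct vertices of $V^\circ$.
\end{lemma}
\begin{proof}
Let $B$ be a largest set with $|B|\le\mu$ and $|N(B)|\le(d+2)|B|$, and put $V^\circ=V(G)\setminus B$. Suppose that some $X\subseteq V^\circ$ with $0<|X|\le2\mu$ has fewer than $(d+2)|X|$ external neighbors in $V^\circ$. Then $\mu<|B\cup X|\le3\mu$, and so $m-4\mu\le|N(B\cup X)|\le3(d+2)\mu$, which is false. Hence any one or two vertices form an edgeless extendable subgraph of $G[V^\circ]$.

For (b), start with the marked vertices, add the path between them, and then add leaves. For (a), first make $J$ connected by adding bridges, raising the degrees by at most $2$. The resulting graph can be built from one vertex, with each cycle added as a leaf followed by a path.
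\end{proof}

\subsection{Decomposing the target graph}
In this subsection $H$ is any pseudoforest with at most $n$ vertices, maximum degree at most $\Delta$ and girth $\omega(\log n)$. A \emph{branch} is a vertex set that induces a tree and is left by at most one edge.

\begin{lemma}\label{lem:cut}
Let $v(H)=n$ and fix $0<\gamma<1/(10\Delta)$. There is a set $V_0$ with $\gamma n\le|V_0|\le5\Delta\gamma n$ and $|N(V_0)|\le2$. If $|N(V_0)|=2$, then every path between these two vertices through $V_0$ has length at least $\log n$.
\end{lemma}
\begin{proof}
If some branch has at least $\gamma n$ vertices, take a minimal such branch. It has at most $\Delta\gamma n+1$ vertices. If every component has at most $4\Delta\gamma n$ vertices, take a union of components. Otherwise some component with more than $4\Delta\gamma n$ vertices contains a cycle, and each vertex of this cycle, together with the trees hanging from it, accounts for at most $\Delta\gamma n$ vertices. By averaging, some subpath of the cycle with $\lceil\log n\rceil$ vertices accounts for $o(n)$ vertices. Extend it until it first accounts for at least $\gamma n$ vertices, and let $V_0$ consist of these.
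\end{proof}

The \emph{$a$-trunk} of $H$ is obtained by deleting every vertex that lies in a branch of $H$ with at most $a$ vertices.

\begin{lemma}\label{lem:trunk}
Let $S$ be the $a$-trunk of $H$. The components of $H-V(S)$ are branches with at most $2a$ vertices. At most $3n/a$ vertices of $S$ have degree other than $2$ in $S$.
\end{lemma}
\begin{proof}
If two branches intersect or are adjacent, and neither contains the other, then their union is a tree component. This gives the first claim. A vertex of degree at most $1$ in $S$ forms a branch together with the deleted components adjacent to it. These branches are disjoint and each has more than $a$ vertices, so there are at most $n/a$ such vertices. As $e(S)\le v(S)$, at most $2n/a$ vertices have degree $3$ or more.
\end{proof}

Let $L=\lceil\log n/\sqrt{\log\log n}\rceil$. A \emph{patch} is either a branch, or a set that induces a tree and is left by exactly two edges, whose ends in the set are at distance at least $L$ in that tree. Patches are the sets that we can embed anew by Lemma \ref{lem:embed}(b).

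\begin{lemma}\label{lem:patch}
Let $v(H)\ge n/2$. There are sets $A'\subseteq A\subseteq V(H)$ and patches $Y(x)\ni x$, for $x\in A$, with the following properties.

(a) $|A|=v(H)-o(n)$ and $|A'|\ge n^{1-o(1)}$.

(b) Each $Y(x)$ has $n^{o(1)}$ vertices, and each vertex lies in $Y(x)$ for at most $n^{o(1)}$ choices of $x$.

(c) If $x\in A'$, then $Y(x)$ contains all vertices within distance $2$ of $x$, and every component of $H[Y(x)\setminus N[x]]$ is a patch.
\end{lemma}
\begin{proof}
Let $S$ be the $a$-trunk with $a=\Delta^{3L}=n^{o(1)}$. For $x\notin V(S)$ let $Y(x)$ be the component of $H-V(S)$ that contains $x$. Call $x\in V(S)$ \emph{central} if it is the middle vertex of a path on $2L+5$ vertices that all have degree $2$ in $S$. In this case let $Y(x)$ consist of the path and the components of $H-V(S)$ adjacent to it. By Lemma \ref{lem:trunk} and the girth assumption, only $O(Ln/a)$ vertices of $S$ are not central. Let $A$ consist of all the other vertices of $H$. Then (b) is clear.

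Property (c) holds for central vertices, and for vertices at distance at least $L+3$ from $S$. If $v(S)\ge n/\sqrt a$, there are $n^{1-o(1)}$ vertices of the first kind. Otherwise all but $\Delta^{L+3}n/\sqrt a=o(n)$ vertices are of the second kind.
\end{proof}

\section{Constructing a spanning tree fast and on-line}\label{sec:alg}
We now prove Theorem \ref{thm:main}. Fix $0<\e<1/10$, and take $d$ and $c_0$ from Proposition \ref{prop:conf}. Choose $j_0$ with $(1-c_0)^{j_0}\le\e$, and set
$$k=4dj_0,\qquad\gamma=\frac{\e^2}{10^4k\Delta},\qquad\eta=\frac\gamma{10},\qquad c_1=\frac{10^3(2\Delta+4)^2}{\eta^2}.$$
Then choose a sufficiently large integer $s$, and finally a sufficiently small $\delta>0$. All of these are constants.

Take $V_0$ from Lemma \ref{lem:cut}. Let $Q=N(V_0)$ and $H_1=H-V_0$. Let $H_0$ be the graph on $V_0\cup Q$ formed by the edges of $H$ that meet $V_0$.

The algorithm has six phases, and it stops if one of them returns FAILURE. Phases 1 and 2 construct an embedding $\phi$ of all but $n^{1-\delta}$ vertices of $H_1$. A vertex of $[n]$ is \emph{unused} if it is not in the current image of $\phi$. Phase 3 gives almost every unused vertex $k$ random neighbors in a set $W$ of unused vertices. Phases 4 and 5 complete the embedding of $H_1$ without touching $W$, in such a way that every unused vertex has such neighbors. Phase 6 embeds $H_0$.

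Let $S$ be the $s^3$-trunk of $H_1$, and let $m_1=\lceil(v(S)+3\eta n)/s\rceil$.

\begin{algorithm}[H]
\caption{Phase 1}
\begin{algorithmic}[1]
\State Start with $m_1+\lceil\eta n/s\rceil$ disjoint paths, each a single vertex.
\State While fewer than $m_1$ paths have $s$ vertices, $\Wait$ for an edge from the last vertex of a shorter path to a vertex on no path, and extend that path.
\State Let $\cP$ contain one arc for each pair of ends of different $s$-vertex paths. Run $\Spr(\cP,2c_1n/m_1)$.
\State If the selected edges contain a copy of $S$, let $\phi$ be an embedding. Else return FAILURE.
\end{algorithmic}
\end{algorithm}

Throughout line 2 there are at least $\eta n/s$ short paths, and at least $\gamma n/2$ vertices lie on no path. So the expected number of idle rounds in this phase is $O(n/K)$. By Lemma \ref{lem:trunk}, $v(S)\le e(S)+3n/s^3$. Hence line 2 costs at most $e(S)+\gamma n$. Line 3 has expected cost at most $4c_1m_1\le\gamma n$.

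The vertices of degree $2$ in $S$ span at most $3\Delta n/s^3$ paths and $o(n)$ cycles. Cut each of these into segments of $s$ vertices, leaving fewer than $s$ vertices over. Contract the segments to obtain a graph $S^*$. It is a pseudoforest of girth $\omega(\log n)$, and
$$v(S^*)\le v(S)/s+7\Delta n/s^2\le(1-\eta)m_1.$$
Line 3 acquires each pair of ends independently with some probability $p\ge c_1/m_1$. Apply \eqref{eq:joined} and Lemma \ref{lem:embed}(a), with degree parameter $2\Delta+4$ and $\mu=\lfloor\eta m_1/(20(2\Delta+4))\rfloor$. They show that $G(m_1,p)$ contains $S^*$ w.h.p.

To embed $S$ we assign a different path to each vertex of $S^*$. A segment uses its whole path, in a fixed direction, and any other vertex uses only the first vertex of its path. Each edge of $S^*$ then requires one particular edge among the four that join the ends of two paths.

We use McDiarmid's coupling \cite{McD}. If the four edges between two paths were always present together, with probability $p$, then a suitable assignment would exist w.h.p. Make them independent, for one pair of paths at a time. Given all the other edges, either these four are irrelevant, or we succeed exactly when one of a certain nonempty subset of them is present. So no step decreases the probability of success. Thus w.h.p.\ Phase 1 does not fail.

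\begin{algorithm}[H]
\caption{Phase 2}
\begin{algorithmic}[1]
\State In each component of $H_1$ that misses $S$, embed one vertex at an unused vertex.
\State While more than $n^{1-\delta}$ vertices of $H_1$ are not embedded, $\Wait$ for an edge $\phi(y)w$ such that $w$ is unused and $y$ has a neighbor $x$ in $H_1$ that is not embedded. Set $\phi(x)=w$.
\end{algorithmic}
\end{algorithm}

At every step, the vertices of $H_1$ that are not embedded form branches of size at most $2s^3$, each joined to the embedded part by exactly one edge. When $r$ vertices remain, at least $\gamma nr/(2\Delta s^3)$ edges are acceptable. The expected number of idle rounds is therefore at most
$$\sum_{n^{1-\delta}<r\le n}\frac{2\Delta s^3n}{\gamma Kr}\le\frac{3\Delta s^3\delta}{\gamma}\cdot\frac{n\log n}K .$$
We call the branches that remain at the end \emph{gaps}. The operation $\Wait$ is not used again, and its total cost is at most $e(H)+\gamma n$.

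Let $U$ be the set of unused vertices, so that $|V_0|\le|U|\le|V_0|+n^{1-\delta}$.

\begin{algorithm}[H]
\caption{Phase 3}
\begin{algorithmic}[1]
\State Take $U_1\subseteq U$ of size $\lceil3|U|/4\rceil$ and run $\Spr(U_1\times U_1,100kn/|U_1|)$.
\State Let $W$ be the largest subset of $U_1$ in which every vertex has acquired at least $k$ arcs into $W$. If $|W|<3|U_1|/4$ then return FAILURE. Declare the vertices of $W$ \emph{anchored}.
\State Repeat $\lceil\delta\log n\rceil$ times: let $U'$ be the set of vertices of $U$ that are not anchored, run $\Spr(U'\times W,100kn/|W|)$, and declare anchored every vertex that acquires at least $k$ arcs in this run.
\State If more than $n^{1-\delta}$ vertices of $U$ are not anchored then return FAILURE.
\end{algorithmic}
\end{algorithm}

Arcs are counted with multiplicity. The set $W$ can be found by repeatedly deleting a vertex with fewer than $k$ arcs into what remains. If line 2 fails, then each of the first $\lceil|U_1|/4\rceil$ deleted vertices has fewer than $k$ arcs into the rest of $U_1$. This has probability at most
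$$2^{|U_1|}\Pr(Po(70k)<k)^{|U_1|/4}=o(1).$$
In each repetition of line 3, a vertex stays unanchored with probability at most $e^{-2}$. By Markov's inequality, w.h.p.\ line 4 does not fail. The expected cost of the phase is at most $300k|U|$. The expected number of idle rounds is at most $(300k\delta/\gamma)\,n\log n/K$.

Whenever a vertex is declared anchored, here or later, choose $k$ of its arcs into $W$ at random. Call their heads its \emph{anchors}. For a fixed set $W'$, the event $W=W'$ is determined by the arcs leaving the vertices outside $W'$ and by the \emph{number} of arcs from each vertex of $W'$ into $W'$. Until Phase 6 the algorithm uses only such numbers. Therefore:
\begin{equation}\label{eq:anchors}
\text{given all the other information used, the anchors are independent and uniform in }W.
\end{equation}

There are now two kinds of \emph{defects}. The first is a gap, and its \emph{site} is the image of the embedded vertex adjacent to it. The second is a vertex of $U$ that is not anchored, which is its own site. There are at most $2n^{1-\delta}$ defects, and at most $\Delta$ of them share a site. Let $B$ be the set of sites.

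Apply Lemma \ref{lem:patch} to $H_1$; neighborhoods in Phases 4 and 5 refer to $H_1$. Remove from $A$ and $A'$ every $x$ for which $N[Y(x)]$ meets the closed neighborhood of a gap. This removes at most $n^{1-\delta+o(1)}$ vertices. So $|A|\ge(1-6\Delta\gamma)n$ and $|A'|\ge n^{1-o(1)}$, and $\phi(A)$ is disjoint from $B$. Let $M=\lceil\sqrt{\log n}\rceil$.

\begin{algorithm}[H]
\caption{Phase 4}
\begin{algorithmic}[1]
\State Let $\cP=(B\times\phi(A))\cup(\phi(A)\times B)$. Run $\Spr(\cP,(1+\e)(\log n)/2)$.
\State If some site lies on fewer than $\Delta^2M$ of these arcs then return FAILURE.
\end{algorithmic}
\end{algorithm}

The number of arcs at a site is Poisson with mean between $(1+\e/2)\log n$ and $2\log n$. So the phase fails with probability at most $|B|\,n^{-1-\e/2+o(1)}=o(1)$. Its expected cost is $o(n)$, and w.h.p.\ it has at most $(1+2\e)n\log n/2K$ idle rounds. Given the numbers of arcs, their other ends are independent and uniform in $\phi(A)$.

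For each defect we now set up $M$ \emph{attempts}, giving each attempt its own $\Delta$ arcs at the site $v$. Let $\phi(z_1),\dots,\phi(z_\Delta)$ be the other ends of these arcs. An attempt is the following proposed change to $\phi$.
\begin{itemize}
\item Suppose that the defect is a gap $Y$, and let $x\in Y$ be the end of the edge that leaves $Y$. Vacate the patch $Y(z_1)$ and embed $x$ at $\phi(z_1)$. It remains to fill $Y(z_1)$ and the components of $Y\setminus\{x\}$.
\item Suppose that the defect is the unanchored vertex $v$. Choose $x\in A'$ uniformly at random, and let $j$ be its degree. Vacate $Y(x),Y(z_1),\dots,Y(z_j)$. Embed $x$ at $v$, and embed its neighbors at $\phi(z_1),\dots,\phi(z_j)$. It remains to fill $Y(z_1),\dots,Y(z_j)$ and the components of $Y(x)\setminus N[x]$.
\end{itemize}
In both cases there are $O(1)$ sets to fill, and each is a patch with $n^{o(1)}$ vertices.

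Order all the attempts. An attempt is \emph{clean} if the closed neighborhoods of the patches it vacates are disjoint from each other and from those of all the earlier attempts. By Lemma \ref{lem:patch}, given the earlier attempts, an attempt is not clean with probability at most $n^{-\delta+o(1)}$. So a given defect has fewer than $M/2$ clean attempts with probability at most $2^Mn^{-\delta M/3}=o(1/n)$.

Consider a clean attempt. For each edge that leaves a patch to be filled, call the proposed image of its outer end a \emph{terminal}. Call the old images of the vacated patches \emph{released}, except for the vertices $\phi(z_i)$ that have been given a new role. The attempt has $O(1)$ terminals and $n^{o(1)}$ released vertices. All of them are old images of vertices in the closed neighborhoods of its vacated patches. Hence different clean attempts share none of them. In particular, no site is a terminal, so the sites need no further edges.

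Choose a set $R\subseteq U\setminus W$ of $\lfloor n/\log^{0.2}n\rfloor$ anchored vertices.

\begin{algorithm}[H]
\caption{Phase 5}
\begin{algorithmic}[1]
\State Run $\Spr(R\times R,\log^{0.3}n)$, and let $G_R$ be the resulting graph.
\State Run $\Spr(\cP,\delta\log n)$, where $\cP$ consists of the arcs from released vertices to $W$ and from terminals to $R$. Declare anchored every released vertex that acquires at least $k$ arcs.
\State Process the clean attempts in order. An attempt \emph{succeeds} if its released vertices are anchored and each of its patches is filled, as described below, by reserving new vertices of $R$.
\State If some defect has no successful attempt then return FAILURE. Else carry out one successful attempt for each defect.
\end{algorithmic}
\end{algorithm}

Let $\mu=\lfloor|R|/\log^{0.02}n\rfloor$. By \eqref{eq:joined}, $G_R$ is $\mu$-joined w.h.p., and we condition on such a $G_R$. At most $n^{1-\delta+o(1)}$ vertices of $R$ are ever reserved. To fill a patch, apply Lemma \ref{lem:embed} to the unreserved part of $G_R$, with degree parameter $\lfloor\log^{0.01}n\rfloor$. The distance required in part (b) is $O(\log n/\log\log n)\le L$, and $|V^\circ|=(1-o(1))|R|$.

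Let $j_1=\lceil\log^{0.7}n\rceil$. A terminal acquires a Poisson number of arcs into $R$, with mean $\Theta(\log^{0.8}n)$. So, with probability $1-O(e^{-j_1})$, every edge that leaves a patch of the attempt can be given its own $j_1$ arcs from its terminal. Their heads are independent and uniform in $R$.

For each $i\le j_1$, with probability at least $1/2$ the $i$th heads belonging to the at most two edges that leave the patch are distinct vertices of $V^\circ$. If this happens for some $i$, then Lemma \ref{lem:embed}(b) embeds the patch with the inner ends of these edges at those heads. The patch is then correctly joined to its terminals, and we reserve its image. A patch that is left by no edge can be embedded with any vertex marked.

A released vertex is not anchored with probability at most $n^{-\delta\gamma/2+o(1)}$. Altogether, given the outcomes of the earlier attempts, a clean attempt fails with probability at most $\exp(-\log^{0.6}n)$. The probability that $M/2$ clean attempts of a given defect all fail is at most $\exp(-\frac12\log^{1.1}n)=o(1/n)$. Thus w.h.p.\ Phase 5 does not fail. Its expected cost is $o(n)$, and its expected number of idle rounds is at most $2\delta n\log n/K$.

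The attempts that are carried out change $\phi$ on disjoint, non-adjacent parts of $H_1$, and they use disjoint sets of vertices. So $\phi$ is now an embedding of all of $H_1$. Exactly $|V_0|$ vertices are unused. They are all anchored, and they include $W$.

Let $U^*$ consist of the unused vertices and $\phi(Q)$, and let $m=|U^*|=v(H_0)$. Then $m/2\le|W|\le0.8m$.

\begin{algorithm}[H]
\caption{Phase 6}
\begin{algorithmic}[1]
\State Run $\Spr(\phi(Q)\times W,\delta\log n)$ to anchor those vertices of $\phi(Q)$ that are not yet anchored.
\State Run $\Spr(U^*\times(U^*\setminus W),\,n/|U^*\setminus W|)$ a total of $k$ times.
\State If the selected edges contain no copy of $H_0$ on $U^*$ that agrees with $\phi$ on $Q$ then return FAILURE.
\end{algorithmic}
\end{algorithm}

The expected cost is $km+o(n)$, and the expected number of idle rounds is at most $2\delta n\log n/K$.

\begin{lemma}\label{lem:last}
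Phase 6 returns FAILURE with probability at most $\e+o(1)$.
\end{lemma}
\begin{proof}
As $|Q|\le2$, w.h.p.\ all of $U^*$ is anchored after line 1. For $v\in U^*$ and $i\le k$, define the \emph{$i$th sample} of $v$ as follows. With probability $1-1/e>1/2$, the vertex $v$ acquires an arc in the $i$th run of line 2. In that case, with probability $(1-|W|/m)/(1-1/e)$, the sample is the head of a random such arc. In all other cases it is the $i$th anchor of $v$. By \eqref{eq:anchors}, the $km$ samples are independent and exactly uniform in $U^*$.

Split the samples of each vertex into $j_0$ groups of size $4d$. Within a group, give four samples to each slot in $U^*\times[d]$, and turn each sample into a uniform slot by appending a random element of $[d]$. With probability $1-O(1/m)$, every slot has three distinct samples other than itself. The first three such samples form a random $3$-out graph on the slots. By Bohman and Frieze \cite{BF} this graph is Hamiltonian w.h.p., so it has a perfect matching. Choose one of its perfect matchings uniformly at random. By symmetry, this is a uniformly random perfect matching of the slots.

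Up to an event of probability $o(1)$, the selected graph therefore contains the non-loop edges of $j_0$ independent copies of $G^*(m,d)$. Identify $V(H_0)$ with $U^*$ by a bijection that agrees with $\phi$ on $Q$. By Lemma \ref{lem:cut}, Proposition \ref{prop:conf} applies to $H_0$ and $Q$. All the copies fail with probability at most $(1-c_0)^{j_0}\le\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
With probability at least $1-\e-o(1)$, no phase returns FAILURE. The embeddings of $H_1$ and $H_0$ then combine into a copy of $H$.

The $\Wait$ operations cost at most $e(H)+\gamma n$. The expected total cost of the $\Spr$ operations is at most $\gamma n+301k|U|+o(n)\le\e^2n$. For small enough $\delta$, the expected number of idle rounds outside Phase 4 is at most $\e^2n\log n/K$. Apply Markov's inequality to these two quantities. With probability at least $1-3\e-o(1)$, the algorithm builds $H$ from at most $e(H)+2\e n$ edges within
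$$e(H)+2\e n+(1+4\e)\frac{n\log n}{2K}$$
rounds. This holds for every fixed $\e$, so the theorem follows by letting $\e=\e(n)$ tend to $0$ slowly enough. The process was used only through Lemma \ref{lem:ops}, so the proof also covers Remark \ref{rem:var}.
\end{proof}

\section{The price of short cycles}\label{sec:lower}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
At least $r=\lceil n/(2A\log n)\rceil$ components of $H$ contain a cycle and have at most $2A\log n$ vertices. Let $b=e(H)+\lfloor cn\rfloor$, and number the selected edges in their order of selection.

Fix $I\subseteq[b]$ with $|I|=e(H)$. At any given round, consider the graph formed by the edges selected so far whose numbers lie in $I$. Call an edge \emph{closing} if both of its ends lie in one component of this graph with at most $2A\log n$ vertices. There are at most $An\log n$ closing edges. So in either version of the process, given the past, a round shows a closing edge with probability at most $3AK(\log n)/n$.

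If the edges numbered by $I$ form a copy of $H$, then the last edge of each of the $r$ cycles above was closing when it was shown. This has probability at most
$$\binom tr\Big(\frac{3AK\log n}n\Big)^r\le\Big(\frac{3eAtK\log n}{rn}\Big)^r\le n^{-r/3}\le e^{-n/(6A)}.$$
For small $c$, there are at most $(2e/c)^{cn}\le e^{n/(7A)}$ choices of $I$. So every algorithm succeeds with probability $o(1)$.
\end{proof}

\section{Concluding Remarks}
1. Let $K=\Theta(\log n)$ and let $T$ be a tree with many leaves. The minimum degree argument gives only
$$t\ge(1-o(1))\max\Big\{1,\ \frac12+\frac{\log n}{2K}\Big\}n,$$
because a vertex that receives a single edge may serve as a leaf. Theorem \ref{thm:main} is within a factor $3/2+o(1)$ of this bound. It would be interesting to determine how the optimal time depends on $T$ in this range.

2. Does Theorem \ref{thm:main} hold for every graph of bounded degree in which each subgraph $F$ satisfies $e(F)\le(1+o(1/\log n))(v(F)-1)$? A long subdivision of a cubic expander is such a graph. It has no cut as in Lemma \ref{lem:cut}, so our approach would need a version of Proposition \ref{prop:conf} with many prescribed vertices.

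3. Our algorithm is designed for one tree. How many edges must be selected, within $(1/2+o(1))n\log n$ steps of the random graph process, to build a graph that contains all the spanning trees of maximum degree $\Delta$ at once?

\begin{thebibliography}{99}
\bibitem{AKSz} M. Ajtai, J. Koml\'os and E. Szemer\'edi. First occurrence of Hamilton cycles in random graphs. \emph{North-Holland Math. Studies} 115:173--178, 1985.
\bibitem{AKS} N. Alon, M. Krivelevich and B. Sudakov. Embedding nearly-spanning bounded degree trees. \emph{Combinatorica} 27:629--644, 2007.
\bibitem{Ana} M. Anastos. Constructing Hamilton cycles and perfect matchings efficiently. arXiv:2209.09860, 2022.
\bibitem{BF} T. Bohman and A. Frieze. Hamilton cycles in 3-out. \emph{Random Structures \& Algorithms} 35:393--417, 2009.
\bibitem{Bol} B. Bollob\'as. The evolution of sparse graphs. In \emph{Graph Theory and Combinatorics}, pages 35--57. Academic Press, 1984.
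\bibitem{CC} M. Chertkov and V. Chernyak. Loop series for discrete statistical models on graphs. \emph{J. Stat. Mech.}, P06009, 2006.
\bibitem{CLZ} A. Cohen Antonir, L. Lichev and M. Zhukovskii. Universality in random graphs via optimal linking systems: trees and beyond. arXiv:2608.06358, 2026.
\bibitem{DHZ} S. Diskin, I. Hoshen and M. Zhukovskii. Tree tilings in random regular graphs. arXiv:2412.19756.
\bibitem{Dob} R. L. Dobrushin. Estimates of semi-invariants for the Ising model at low temperatures. \emph{Amer. Math. Soc. Transl. Ser. 2} 177:59--81, 1996.
\bibitem{EGNS} A. Espuny D\'iaz, F. Garbe, T. Naia and Z. Smith. Graph factors and powers of Hamilton cycles in the budget-constrained random graph process. arXiv:2502.20870, 2025.
\bibitem{FP} J. Friedman and N. Pippenger. Expanding graphs contain all small trees. \emph{Combinatorica} 7:71--76, 1987.
\bibitem{FKM} A. Frieze, M. Krivelevich and P. Michaeli. Fast construction on a restricted budget. \emph{Random Structures \& Algorithms} 67:e70031, 2025.
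\bibitem{Hax} P. Haxell. Tree embeddings. \emph{J. Graph Theory} 36:121--130, 2001.
\bibitem{HKS} D. Hefetz, M. Krivelevich and T. Szab\'o. Sharp threshold for the appearance of certain spanning trees in random graphs. \emph{Random Structures \& Algorithms} 41:391--412, 2012.
\bibitem{KLW} J. Kahn, E. Lubetzky and N. Wormald. Cycle factors and renewal theory. \emph{Comm. Pure Appl. Math.} 70:289--339, 2017.
\bibitem{KLS} M. Krivelevich, E. Lubetzky and B. Sudakov. Hamiltonicity thresholds in Achlioptas processes. \emph{Random Structures \& Algorithms} 37:1--24, 2010.
\bibitem{Lic} L. Lichev. $d$-connectivity of the random graph with restricted budget. \emph{J. Graph Theory} 108:293--312, 2025.
\bibitem{McD} C. McDiarmid. Clutter percolation and random graphs. \emph{Math. Programming Studies} 13:17--25, 1980.
\bibitem{MonComb} R. Montgomery. Sharp threshold for embedding combs and other spanning trees in random graphs. arXiv:1405.6560, 2014.
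\bibitem{Mon} R. Montgomery. Spanning trees in random graphs. \emph{Advances in Mathematics} 356:106793, 2019.
\bibitem{RW} R. W. Robinson and N. C. Wormald. Almost all regular graphs are Hamiltonian. \emph{Random Structures \& Algorithms} 5:363--374, 1994.
\end{thebibliography}
\end{document}
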